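\documentclass{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noadjust]{cite}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\SNR}{\mathtt{SNR}}
\newcommand{\tL}{\widetilde{L}}

\title{Fundamental limits of learning from a noisy stream:\\
Can more samples or more passes replace memory?}
\author{Claude}
\date{Autonomous unpublished manuscript}

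\begin{document}
\maketitle

\begin{abstract}
We study the memory needed to learn an $n$-bit parity from a stream of $T$
random examples whose labels arrive over a noisy channel. When each label is
correct with probability $(1+\varepsilon)/2$, we show that a learner making $q$
passes needs $\Omega(n^2/(q\varepsilon^2))$ bits of memory, unless
$qT=2^{\Omega(n)}$. For one pass this is optimal, and it proves a conjecture of
Garg, Kothari, Liu, and Raz, who obtained $\Omega(n^2/\varepsilon)$. The
dependence on $q$ improves on earlier work even without noise: previous bounds
reach about $\log\log n$ passes, while ours shows that a learner with $O(n)$
bits needs $\Omega(n)$ passes. The result holds for every learning problem whose
matrix is a two-source extractor. For labels sent over a Gaussian channel and a
constant number of passes, we determine the memory to be
$\Theta\big(n^2(1+1/(\SNR\log T))\big)$, for $T$ ranging from polynomial to
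exponential. At low SNR, analog channel outputs can therefore save a factor of
$\log T$ in memory over hard decisions.
\end{abstract}

\tableofcontents

\section{Introduction}
Some learning problems are easy for a learner that can store its examples and
intractable for one that cannot. The systematic study of this phenomenon began
with \cite{Shamir14,SVW16}. Raz \cite{Raz16} then proved that learning an
$n$-bit parity from a stream of random linear equations takes either
$\Omega(n^2)$ bits of memory or exponentially many equations. Thus, up to a
constant factor, one cannot improve on storing $n$ equations and solving them.

Two basic extensions of this theorem have been harder to obtain. The first
concerns noise. If each label is correct with probability $(1+\varepsilon)/2$,
an equation carries about $\varepsilon^2$ bits of information, and storing
enough equations costs about $n^2/\varepsilon^2$ bits. Garg, Kothari, Liu, and
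Raz \cite{GKLR21} proved a lower bound of $\Omega(n^2/\varepsilon)$ and
conjectured that $\Omega(n^2/\varepsilon^2)$ is the truth. The second concerns
learners that may read the stream again. Garg, Raz, and Tal \cite{GRT19} treated
two passes. Lyu, Tal, Wu, and Yang \cite{LTWY23} obtained the quadratic bound
for any constant number $q$ of passes, but their constants decay doubly
exponentially in $q$.

We prove one theorem that covers both extensions. A $q$-pass learner for noisy
parities needs $\Omega(n^2/(q\varepsilon^2))$ bits of memory, unless it reads
exponentially many samples in total. This settles the conjecture of
\cite{GKLR21} and replaces the doubly exponential loss in \cite{LTWY23} by a
linear one. The theorem allows any binary-input channel. For the Gaussian
channel it gives a tight tradeoff in which additional samples do reduce the
memory, but only by a factor logarithmic in their number.

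Raz's theorem has been extended to many other problems; see
\cite{KRT17,Raz17,MM18,BOY18,GRT18}. We work in the framework of \cite{GRT18},
where the matrix of labels is only assumed to be a two-source extractor. Our
bound therefore also applies to the problems treated there, which include sparse
parities and low-degree polynomials.

Our approach to noise has a parallel in the work of Jha, Mayekar, and Tyagi
\cite{JMT21} on over-the-air optimization, which builds on
\cite{ACST20,ACMT21}. They show that a weak channel multiplies the cost of
optimization by $1/\SNR$. The tool behind this is an average-information bound,
in which a fixed budget of bits is shared among many coordinates and the bias of
a coordinate enters quadratically. We prove a bound of this kind with the
samples of the stream in place of the coordinates (Lemma~\ref{l:avg}). It is the
reason that $\varepsilon^2$ appears in our result rather than $\varepsilon$.

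Several ingredients are borrowed. Lemma~\ref{l:avg} is a version of
Chang's lemma \cite{Chang02}. Its proof combines the entropy arguments of
\cite{IMR14,Lee17} with projection onto flat distributions as in \cite{BHK09} and
a sample-compression union bound \cite{LW86}. Truncating large likelihoods and
counting the rare samples that correlate with the learner's knowledge are ideas
from \cite{Raz17,GRT18}. Running the passes side by side and inducting on them
follows \cite{GRT19,LTWY23}. To our knowledge, two steps are new: a backward
betting argument that applies the average-information bound to a learner that
forgets, and a fourth-moment argument that moves from one pass to the next
without loss.

Section~\ref{s:setup} describes the model and Section~\ref{s:results} states the
results. Section~\ref{s:proofs} contains the proofs, and
Section~\ref{s:conclusion} lists what remains open.

\section{Problem formulation and preliminaries}\label{s:setup}
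\subsection{Learning problems and extractors}
A learning problem is a matrix $M:\A\times\X\to\{-1,1\}$, where $\A$ and $\X$ are
finite. A secret $x$ is drawn uniformly from $\X$, and rows $a_1,\dots,a_T$ are
drawn independently and uniformly from $\A$. The label of $a_t$ is $M(a_t,x)$.
We write $M_a=M(a,\cdot)$, and $\avg{h}=|\X|^{-1}\sum_x h(x)$ for a function $h$
on $\X$. We use $\log$ for base $2$ and $\ln$ for base $e$.

\begin{defn}\label{d:ext}
For $k,\ell,r>0$, the matrix $M$ is a \emph{$(k,\ell,r)$-extractor} if every
$h:\X\to[0,\infty)$ with $\max h\le 2^\ell\avg{h}$ satisfies
\[
|\avg{hM_a}|\le 2^{-r}\avg{h}
\]
for all but a $2^{-k}$ fraction of the rows $a$.
\end{defn}

The $L_2$-extractors of \cite{GRT18} satisfy this definition with the same
parameters, because $\avg{h^2}^{1/2}\le\max h$. Taking $h$ to be a point mass
shows that every extractor has $|\X|>2^\ell$.

In the \emph{parity problem}, $\A=\X=\mathbb{F}_2^n$ and
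$M(a,x)=(-1)^{a\cdot x}$. For $h$ as in the definition, Parseval's identity gives
$\sum_a\avg{hM_a}^2=\avg{h^2}\le 2^\ell\avg{h}^2$. Hence at most $2^{\ell+2r}$
rows are exceptional, and $M$ is an $(n/4,n/4,n/4)$-extractor.

\subsection{Channels}
The labels pass through a memoryless channel $W$ with input alphabet $\{-1,1\}$.
The $t$th \emph{sample} is $Z_t=(a_t,Y_t)$, where
$Y_t\sim W(\cdot\mid M(a_t,x))$. Let $Q$ be the output distribution for a uniform
input. There is a function $\xi$ with values in $[-1,1]$ such that
\[
\frac{dW(\cdot\mid b)}{dQ}(y)=1+b\,\xi(y),\qquad b\in\{-1,1\}.
\]
The number $|\xi(y)|$ measures the reliability of the output $y$. Two channels
are of particular interest.
\begin{enumerate}
\item The binary symmetric channel $\mathrm{BSC}_\varepsilon$ preserves its input
with probability $(1+\varepsilon)/2$. Here $\xi(y)=\varepsilon y$, and
$\varepsilon=1$ is the noiseless case.
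\item The Gaussian channel $\mathrm{AWGN}_{\SNR}$ outputs $b\sqrt{\SNR}+G$, where
$G\sim\mathcal N(0,1)$. Here $\xi(y)=\tanh(y\sqrt{\SNR})$.
\end{enumerate}

\subsection{Learners with bounded memory}
A \emph{$q$-pass learner with $S$ bits} has at most $2^S$ states and a fixed
initial state. It reads $Z_1,\dots,Z_T$ in this order $q$ times, seeing the same
samples and the same noise each time. Its next state is an arbitrary measurable
function of its current state, the current sample, the pass number, and the
position in the stream. Its final state determines an estimate $\hat x$. The
learner may also consult a random string that is independent of the secret and
the samples, at no cost in memory. Computation is unrestricted.

For the parity problem, let $S^*(n,T,q;W)$ be the least $S$ for which such a
learner achieves $\bP(\hat x=x)\ge 2/3$.

\subsection{Benchmarks from prior results}
The strongest earlier bounds that we know of are the following. We state them
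for comparison and do not use them in the proofs.

\begin{thm}[\cite{GKLR21,LTWY23}]
Consider the parity problem.
\begin{enumerate}
\item Over $\mathrm{BSC}_\varepsilon$, a one-pass learner needs
$\Omega(n^2/\varepsilon)$ bits or $2^{\Omega(n)}$ samples.
\item For each $q$ there is a $c_q>0$ such that, without noise, a $q$-pass learner
needs $c_qn^2$ bits or $2^{c_qn}$ samples.
\end{enumerate}
\end{thm}

The constant $c_q$ obtained in \cite{LTWY23} is doubly exponentially small in
$q$, so the second bound is informative for up to about $\log\log n$ passes.

\section{Main results}\label{s:results}
\subsection{Lower bound for learning over a noisy channel}
We first state the general bound. No attempt has been made to optimize the
constants.

\begin{thm}\label{t:LB}
Let $c=10^{-12}$, let $M$ be a $(k,\ell,r)$-extractor, and let
$\varepsilon\in(0,1]$. Suppose that
\begin{equation}\label{e:hyp}
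2qT\le 2^{c\min\{k,\ell,r\}}
\qquad\text{and}\qquad
qS\le \frac{c\,k\ell}{\varepsilon^2}.
\end{equation}
Then, over any binary-input channel, every $q$-pass learner with $S$ bits and $T$
samples satisfies
\[
\bP(\hat x=x)\le 257\cdot 2^{-\ell/100}+2T\cdot Q(|\xi|>\varepsilon).
\]
\end{thm}

Thus the channel enters through the most reliable outputs that are likely to
appear in the stream. Its capacity alone cannot determine the memory. On an
erasure channel, for instance, the learner can skip every erased label.

\subsection{Optimality of storing the samples}
For the binary symmetric channel the last term in Theorem~\ref{t:LB} vanishes.
The case $q=1$ of the next result is the conjecture of \cite{GKLR21}.

\begin{thm}\label{t:BSC}
There are universal constants $c_1,c_2>0$ such that, for all
$\varepsilon\in(0,1]$, $T\ge 8(n+2)/\varepsilon^2$, and $2qT\le 2^{c_1n}$,
\[
\frac{c_1n^2}{q\,\varepsilon^2}\le S^*(n,T,q;\mathrm{BSC}_\varepsilon)
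\le\frac{c_2n^2}{\varepsilon^2}.
\]
With less memory than the lower bound, the success probability is
$2^{-\Omega(n)}$.
\end{thm}

\begin{rem}[Dependence on the number of passes]
Without noise, the bound $qS=\Omega(n^2)$ is also attained at $S=O(n)$.
Wiedemann's algorithm \cite{Wiedemann86} solves a nonsingular $n\times n$ system
over $\mathbb F_2$ with $O(n)$ expected matrix-vector products and $O(n)$ bits of
working memory. One pass supplies one product with a block of $n$ rows, and such
a block is nonsingular with probability greater than $1/4$. It suffices to try a
constant number of blocks and test the candidates on further samples. So a
learner with $O(n)$ bits can succeed in $O(n)$ passes. By Theorem~\ref{t:BSC}, it
needs $\Omega(n)$ passes even with $2^{c_1n/2}$ samples.
\end{rem}

\subsection{Analog outputs and hard decisions}
A long stream of Gaussian outputs contains some unusually reliable ones. The next
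result shows that it is optimal to wait for these and store them.

\begin{thm}\label{t:AWGN}
There are universal constants $c_1,c_2,c_3>0$ such that, for all $\SNR>0$,
$T\ge c_3n^2(1+1/\SNR)^2$, and $2qT\le 2^{c_1n}$,
\[
\frac{c_1n^2}{q}\Big(1+\frac1{\SNR\log T}\Big)
\le S^*(n,T,q;\mathrm{AWGN}_{\SNR})
\le c_2n^2\Big(1+\frac1{\SNR\log T}\Big).
\]
\end{thm}

\begin{rem}
A learner that sees only the sign of each output faces a binary symmetric channel
with $\varepsilon=\Theta(\min\{1,\sqrt{\SNR}\})$. For constant $q$, it needs
$\Theta(n^2(1+1/\SNR))$ bits by Theorem~\ref{t:BSC}. When $\SNR\le1/\log T$, hard
decisions therefore cost a factor of $\Theta(\log T)$ in memory, although they
cost only a constant factor in capacity.
\end{rem}

\section{Proofs}\label{s:proofs}
Sections~\ref{s:method}--\ref{s:LBproof} prove Theorem~\ref{t:LB}. The other two
theorems are then short.

\subsection{Outline of the lower bound}\label{s:method}
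Let $\bP_x$ be the law of the samples when the secret is $x$. Let $\bP_0$ be the
\emph{null law}, under which the samples are i.i.d.\ with $a_t$ uniform and
$Y_t\sim Q$ independent of $a_t$. We measure what the learner knows by the
likelihood ratio between $\bP_x$ and $\bP_0$ of a transition from one state to
another.

Fix a test function on $\X$ and follow its inner product with this ratio
backwards in time. A sample changes the inner product by a factor of at most
$1+\varepsilon\rho$, where $\rho$ is a correlation involving its row. By the
extractor property, only about $qS/k$ samples have a noticeable $\rho$. Using
$\rho\le1$ for these leads to a memory bound of order $k\ell/\varepsilon$. To
gain another factor of $\varepsilon$, we modify the test function whenever $\rho$
is much larger than $\varepsilon$, by placing a small bet on the label of that
row. The bet earns more than the sample can take away. On the other hand, the
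average-information bound limits the total winnings. The outcome is a bound on
the fourth moment of the likelihood ratio, and H\"older's inequality then handles
all the passes.

We assume \eqref{e:hyp} until the end of Section~\ref{s:LBproof}, and set
\[
H=2^{\ell/100},\qquad K=H^{10}.
\]
The first condition in \eqref{e:hyp} implies
\begin{equation}\label{e:num}
\min\{k,\ell,r\}\ge10^{12},\qquad T\le 2^r,\qquad (3T)^{801}\le 2^{k/4},
\qquad qT^2\le H.
\end{equation}

\subsection{An average-information bound for the rows}
The first lemma says that $\ell$ bits of information about the secret give an
average bias of $O(\sqrt{\ell/j})$ to any $j$ labels of the stream. The
information may be chosen after the rows are seen. For a distribution $\mu$ on
$\X$, write $\mu(h)=\sum_x\mu(x)h(x)$. Let $U_B$ be the uniform distribution on
$B\subseteq\X$, and let $U=U_\X$.

\begin{lem}\label{l:avg}
Let $a_1,\dots,a_N$ be independent uniform rows, with $N\le T$. The following
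event $\cG$ has probability at least $1-2^{-\ell}$: for every $B\subseteq\X$ with
$U(B)\ge2^{-\ell}$ and every $D\subseteq[N]$,
\[
\sum_{t\in D}|U_B(M_{a_t})|\le 8\sqrt{|D|\,\ell}.
\]
\end{lem}

\begin{proof}
Put $\theta_j=4\sqrt{\ell/j}$ for $j\in[N]$. Since
$\sum_{j\le|D|}\theta_j\le8\sqrt{|D|\ell}$, the event $\cG$ can fail only if
there are a set $B$, an integer $j$, and a set $I$ of $j$ indices such that
$|U_B(M_{a_t})|\ge\theta_j$ for all $t\in I$. In that case $\theta_j\le1$, so
$j\ge16\ell$. Let $\sigma_t$ be the sign of $U_B(M_{a_t})$.

For $J\subseteq I$, consider the compact convex set of distributions
\[
\cP_J=\big\{\mu:\ \mu(x)\le2^\ell/|\X|\text{ for all }x,\quad
\sigma_t\,\mu(M_{a_t})\ge\theta_j\text{ for all }t\in J\big\}.
\]
It contains $U_B$. Let $\mu_J$ be the unique minimizer over $\cP_J$ of the
relative entropy $\KL(\mu\|U)$, measured in nats. Then
$0\le\KL(\mu_J\|U)\le\ell$. Note that $\mu_J$ is determined by $j$ and
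$(a_t,\sigma_t)_{t\in J}$.

Start from $J=\emptyset$. As long as some $t\in I\setminus J$ has
$|\mu_J(M_{a_t})|\le\theta_j/2$, replace $J$ by $J'=J\cup\{t\}$. In such a step
$\mu_{J'}\in\cP_J$ and $\|\mu_{J'}-\mu_J\|_1\ge\theta_j/2$. The Pythagorean
inequality for relative entropy and Pinsker's inequality
\cite[Section 11.6]{CovTho06} give
\[
\KL(\mu_{J'}\|U)-\KL(\mu_J\|U)\ge\KL(\mu_{J'}\|\mu_J)
\ge\frac{\theta_j^2}{8}=\frac{2\ell}{j}.
\]
The procedure therefore stops with $|J|\le j/2$. At that point,
\begin{equation}\label{e:stuck}
|\mu_J(M_{a_t})|>\theta_j/2\ge T^{-1/2}\ge 2^{-r}
\qquad\text{for all }t\in I\setminus J.
\end{equation}

Now fix $j$, $I$, $J$, and the signs on $J$ in advance, and condition on
$(a_t)_{t\in J}$. If $\cP_J$ is empty, this choice cannot arise. Otherwise
$\mu_J$ is fixed, and the rows indexed by $I\setminus J$ are still independent
and uniform. By Definition~\ref{d:ext}, \eqref{e:stuck} has probability at most
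$2^{-kj/2}$. There are at most $(3T)^j\le2^{kj/4}$ choices for each $j$. Hence
$\cG$ fails with probability at most $\sum_{j\ge16\ell}2^{-kj/4}\le2^{-\ell}$.
\end{proof}

We use the lemma in the following form. On $\cG$, for every $m$, every
$D\subseteq[N]$ with $|D|\le m$, and all signs $(\sigma_t)_{t\in D}$,
\begin{equation}\label{e:tail}
U\Big(\Big\{x:\sum_{t\in D}\sigma_tM(a_t,x)>8\sqrt{m\ell}\Big\}\Big)<2^{-\ell}.
\end{equation}
Indeed, if this set were larger, taking it as $B$ would contradict the lemma.

\subsection{A general moment bound for likelihood ratios}\label{s:moment}
An \emph{automaton} reads $Z_1,\dots,Z_N$ once, where $N\le T$. It has a finite
state set and deterministic transitions that may depend on time. Let $V_t^u$ be
its state after $t$ samples when it is started at $u$.

Call a sample $z=(a,y)$ \emph{tame} if $|\xi(y)|\le\varepsilon$, and put
\[
\phi_z(x)=\big(1+\xi(y)M(a,x)\big)\,\ind{z\text{ is tame}}\in[0,2].
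\]
For every $h\ge0$ and every sample $z$,
\begin{equation}\label{e:onestep}
\avg{h\phi_z}\le\avg h+\varepsilon|\avg{hM_a}|.
\end{equation}

\paragraph{Truncated likelihood ratios.}
Set $\tL^u_0(u,x)=L^u_0(u,x)=1$. For $t\ge1$, define
\begin{align}
\tL^u_t(v,x)&=\bE_0\big[L^u_{t-1}(V^u_{t-1},x)\,\phi_{Z_t}(x)\ \big|\ V^u_t=v\big],
\label{e:rec}\\
L^u_t(v,x)&=\tL^u_t(v,x)\,\ind{\tL^u_t(v,x)\le K}.\notag
\end{align}
Both are set to zero when $\bP_0(V_t^u=v)=0$; such transitions also have
probability zero under every $\bP_x$. We have $L\le K$ and $L\le\tL\le2K$.

Say that the run from $u$ \emph{overflows at time $t$} for the secret $x$ if
$\tL_t^u(V_t^u,x)>K$. Then
\begin{equation}\label{e:ident}
\bP_x\big(V^u_t=v,\ Z_1,\dots,Z_t\text{ are tame, no overflow before time }t\big)
=\bP_0(V^u_t=v)\,\tL^u_t(v,x).
\end{equation}
If overflow at time $t$ is excluded as well, the same identity holds with $L$ in
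place of $\tL$. Both follow by induction on $t$. Indeed, $\phi_z(x)$ is the
likelihood ratio of a tame sample, so the left side of \eqref{e:ident} equals
\[
\sum_{v'}\bP_0(V_{t-1}^u=v')\,L^u_{t-1}(v',x)\,
\bE_0\big[\phi_{Z_t}(x)\ind{Z_t\text{ moves }v'\text{ to }v}\big],
\]
which is the right side by \eqref{e:rec}.

In the next lemma the starting state may depend on the samples, as it does in
every pass after the first.

\begin{lem}\label{l:moment}
Let $Z_1,\dots,Z_N$ have the null law. Let $\omega$ be a random variable on the
same probability space that takes at most $2^{3qS}$ values, each of which
specifies two states $u_\omega$ and $v_\omega$. Suppose that, given $\omega=w$,
the samples have the law $\bP_0(\,\cdot\mid V_N^{u_w}=v_w)$. Then
$\Lambda_\omega=\tL_N^{u_\omega}(v_\omega,\cdot)$ satisfies
\[
\bE\avg{\Lambda_\omega^4}\le256H^8.
\]
\end{lem}

\begin{proof}
We show that every family of test functions $f_w:\X\to[0,1]$ satisfies
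\begin{equation}\label{e:test}
\bE\avg{\Lambda_\omega f_\omega}\le3H^2\,\bE\avg{f_\omega}+H^{-80}.
\end{equation}
This suffices. Taking $f_w=(\Lambda_w/2K)^{p-1}$ gives
$\bE\avg{\Lambda_\omega^p}\le3H^2\,\bE\avg{\Lambda_\omega^{p-1}}+1$ for
$p=1,2,3,4$, and hence $\bE\avg{\Lambda_\omega^p}\le(4H^2)^p$.

\paragraph{1. Parameters and notation.}
Set
\[
\gamma=10^{-8},\qquad \theta=\frac\varepsilon\gamma,\qquad
m=\Big\lceil\frac{\gamma\ell}{\varepsilon^2}\Big\rceil,\qquad
m'=\Big\lfloor\frac{\gamma\ell}{200\,\varepsilon^2}\Big\rfloor .
\]
Since $\gamma\ell\ge200$, we have $m\le2\gamma\ell/\varepsilon^2$ and
$m'\ge\gamma\ell/(400\varepsilon^2)$. With \eqref{e:hyp} and \eqref{e:num}, this
gives
\begin{gather}
m\le800m',\qquad 3qS\le km'/4,\qquad km'/2\ge\ell,\label{e:par1}\\
(1+\varepsilon\theta)^{m'}\le e^{\ell/200}\le H,\qquad
e^{24\varepsilon\sqrt{m\ell}}\le e^{24\sqrt{2\gamma}\,\ell}\le H.\label{e:par2}
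\end{gather}
Moreover, if $\theta<1$, then
\begin{equation}\label{e:par3}
3\varepsilon<1\qquad\text{and}\qquad
(1+\varepsilon\theta)^m\ge2^{\varepsilon\theta m}\ge2^\ell .
\end{equation}

Abbreviate $V_t=V_t^{u_\omega}$, $L_t=L_t^{u_\omega}(V_t,\cdot)$, and
$\tL_t=\tL_t^{u_\omega}(V_t,\cdot)$. Let $\cF_t$ be the $\sigma$-field generated
by $(\omega,V_t,Z_{t+1},\dots,Z_N)$. These fields grow as $t$ decreases. The
event $\{V_N^{u_w}=v_w\}$ depends on the first $t$ samples only through
$V_t^{u_w}$. So, given $\cF_t$, those samples have the null law conditioned on
leading from $u_\omega$ to $V_t$. By \eqref{e:rec},
\begin{equation}\label{e:back}
\bE[L_{t-1}\phi_{Z_t}\mid\cF_t]=\tL_t\qquad\text{pointwise on }\X.
\end{equation}

\paragraph{2. Betting backwards.}
We construct an $\cF_t$-measurable function $g_t:\X\to[0,H]$ and
$\cF_t$-measurable counters $d_t$ and $e_t$, starting from $g_N=1$ and
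$d_N=e_N=0$. For $t=N,N-1,\dots,1$, let
\[
h_t=L_{t-1}f_\omega g_t,\qquad\text{so that }0\le h_t\le KH.
\]
Step $t$ is of one of three types. Quantities not mentioned keep their values.
\begin{itemize}
\item It is \emph{idle} if
$|\avg{h_tM_{a_t}}|\le2^{-r}\avg{h_t}+2^{-\ell}KH$.
\item It is \emph{weak} if it is not idle and
$|\avg{h_tM_{a_t}}|\le\theta\avg{h_t}$. We set $e_{t-1}=e_t+1$.
\item Otherwise it is \emph{strong}. With $\sigma_t$ the sign of
$\avg{h_tM_{a_t}}$, we set $d_{t-1}=d_t+1$ and
\begin{equation}\label{e:bet}
g_{t-1}=\min\big\{H,\ g_t\,(1+3\varepsilon\sigma_tM_{a_t})\big\}.
\end{equation}
\end{itemize}
Strong steps occur only if $\theta<1$, so \eqref{e:par3} applies to them and
$g_{t-1}\ge0$. Define
\[
\Psi_t=\beta_t\,\avg{\tL_tf_\omega g_t},\qquad\text{where }
\beta_t=(1+\varepsilon\theta)^{e_t-d_t}.
\]
We halt as soon as $d_t=m$ or $e_t=m'$, and then put $\Psi_s=\Psi_t$ for all
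$s<t$. We have $\Psi_N=\avg{\Lambda_\omega f_\omega}$, and $\beta_t\le H$ by
\eqref{e:par2}.

\paragraph{3. The effect of one step.}
We claim that, whenever step $t$ is carried out,
\begin{equation}\label{e:step}
\beta_t\avg{h_t\phi_{Z_t}}\le(1+2^{-r})\Psi_{t-1}
+KH^2\big(2^{-\ell}+\mathbf 1_{\cG^c}\big),
\end{equation}
where $\cG$ is the event of Lemma~\ref{l:avg}. For idle and weak steps, this
follows from \eqref{e:onestep} and $L_{t-1}\le\tL_{t-1}$.

For a strong step, let $\rho=|\avg{h_tM_{a_t}}|/\avg{h_t}\in(\theta,1]$. By
\eqref{e:onestep},
\[
(1+\varepsilon\theta)\avg{h_t\phi_{Z_t}}\le(1+\varepsilon\rho)^2\avg{h_t}
\le(1+3\varepsilon\rho)\avg{h_t}
=\avg{L_{t-1}f_\omega\,g_t(1+3\varepsilon\sigma_tM_{a_t})}.
\]
It remains to account for the cap in \eqref{e:bet}. Let $D$ be the set of strong
steps so far, including $t$, so that $|D|\le m$. Then
\[
g_t(1+3\varepsilon\sigma_tM_{a_t})\le
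\min\Big\{2H,\ \exp\Big(3\varepsilon\sum_{s\in D}\sigma_sM_{a_s}\Big)\Big\}.
\]
The cap thus removes at most $H$ at any point. On $\cG$, by \eqref{e:tail} and
\eqref{e:par2}, it acts on at most a $2^{-\ell}$ fraction of $\X$. Since
$L_{t-1}f_\omega\le K$, we obtain
\[
(1+\varepsilon\theta)\avg{h_t\phi_{Z_t}}\le\avg{L_{t-1}f_\omega g_{t-1}}
+KH\big(2^{-\ell}+\mathbf 1_{\cG^c}\big).
\]
Multiplying by $\beta_{t-1}=\beta_t/(1+\varepsilon\theta)$ proves \eqref{e:step}.

Whether step $t$ is carried out is determined by $\cF_t$. If it is, then
\eqref{e:back} shows that the left side of \eqref{e:step} has conditional
expectation $\Psi_t$ given $\cF_t$. If it is not, then $\Psi_{t-1}=\Psi_t$. Hence
\[
\bE\Psi_t\le(1+2^{-r})\,\bE\Psi_{t-1}+2KH^2\,2^{-\ell}.
\]
As $KH^22^{-\ell}=H^{-88}$ and $(1+2^{-r})^N\le3$, iterating gives
\begin{equation}\label{e:iter}
\bE\Psi_N\le3\big(\bE\Psi_0+2NH^{-88}\big).
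\end{equation}

\paragraph{4. Weak steps are few.}
For any fixed $h$ with $0\le h\le KH$, a uniform row $a$ satisfies
\begin{equation}\label{e:rare}
\bP\big(|\avg{hM_a}|>2^{-r}\avg h+2^{-\ell}KH\big)\le2^{-k}.
\end{equation}
The event is empty if $\avg h\le2^{-\ell}KH$, and Definition~\ref{d:ext} applies
otherwise.

Fix a value $w$, a set $D\subseteq[N]$ with $|D|\le m$, signs
$(\sigma_t)_{t\in D}$, and a set $D'\subseteq[N]\setminus D$ of size $m'$. Define
$\bar g_t$ by starting from $\bar g_N=1$ and applying \eqref{e:bet} exactly at
the times in $D$, with these signs. Put
\[
\bar h_t=L_{t-1}^{u_w}(V_{t-1}^{u_w},\cdot)\,f_w\,\bar g_t.
\]
These are functions of the samples alone. We work under the null law, without
conditioning on $\omega$, and condition on $(Z_s)_{s\in D}$. This fixes every
$\bar g_t$. For $t\in D'$, the function $\bar h_t$ is then determined by
$Z_1,\dots,Z_{t-1}$, while $a_t$ is uniform and independent of those samples.
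Applying \eqref{e:rare} in increasing order of $t$, we see that with probability
at most $2^{-km'}$ all the pairs $(\bar h_t,a_t)$, $t\in D'$, violate the
condition for an idle step.

If the construction halts with $m'$ weak steps, then this event occurs for some
choice of $(w,D,\sigma,D')$: take $w=\omega$, the actual strong steps with their
signs, and the actual weak steps. By \eqref{e:num} and \eqref{e:par1}, the number
of choices is at most
\[
2^{3qS}(3T)^{m+m'}\le2^{km'/4}(3T)^{801m'}\le2^{km'/2}.
\]
The construction therefore halts with $m'$ weak steps with probability at most
$2^{-km'/2}\le2^{-\ell}$.

\paragraph{5. The final value.}
There are three cases.
\begin{itemize}
\item If the construction never halts, then $\tL_0=1$ gives
$\Psi_0\le H^2\avg{f_\omega}$.
\item If it halts with $m$ strong steps, then $\beta_t\le H2^{-\ell}$ at that
time, by \eqref{e:par2} and \eqref{e:par3}. So
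$\Psi_0\le2KH^22^{-\ell}=2H^{-88}$.
\item If it halts with $m'$ weak steps, then $\Psi_0\le2KH^2$. This case has
probability at most $2^{-\ell}$.
\end{itemize}
Thus $\bE\Psi_0\le H^2\,\bE\avg{f_\omega}+4H^{-88}$. We substitute this in
\eqref{e:iter}. Since $N\le H$, the additive error is at most
$18H^{-87}\le H^{-80}$, which proves \eqref{e:test}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:LB}}\label{s:LBproof}
The secret is uniform, so we may fix the random string and assume that the
learner is deterministic.

\paragraph{Running the passes side by side.}
Let $R_{i,t}$ be the state of the learner in pass $i$ after $t$ samples. Thus
$R_{1,0}$ is fixed and $R_{i+1,0}=R_{i,T}$. For $0\le j\le q$, put
\[
\mathbf R^j_t=(R_{1,t},\dots,R_{j,t}).
\]
The vector $\mathbf R^j_t$ is a function of $\mathbf R^j_{t-1}$ and $Z_t$. This
update rule defines an automaton, which we call the \emph{level-$j$ automaton}.
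It can be started at any time from any vector of states. The level-$0$ automaton
has a single state.

For $0\le s\le t\le T$, apply the definitions of Section~\ref{s:moment} to the
level-$j$ automaton reading $Z_{s+1},\dots,Z_t$. Let $\tL^j_{s,t}$ and
$L^j_{s,t}$ be the resulting functions on $\X$, evaluated at the starting state
$\mathbf R^j_s$ and the final state $\mathbf R^j_t$. For $s<t$, say that
$(j,s,t)$ \emph{overflows} if $\tL^j_{s,t}(x)>K$ at the true secret $x$. By
\eqref{e:ident} we have $\tL^0_{s,t}\le1$, so nothing overflows at level $0$.

\paragraph{The first overflow.}
Suppose that all samples are tame and some triple overflows. Choose such a triple
with $j$ minimal and, subject to this, with $t$ minimal. Then the following event
$\mathcal B_{j,s,t}$ occurs: all samples are tame, and
\begin{enumerate}
\item $(j,0,t')$ does not overflow for $0<t'\le s$;
\item $(j,s,t')$ does not overflow for $s<t'<t$, but $(j,s,t)$ does;
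\item $(j-1,t,t')$ does not overflow for $t<t'\le T$.
\end{enumerate}

Fix $(j,s,t)$ and let $\omega=(\mathbf R^j_0,\mathbf R^j_s,\mathbf R^j_t)$. It
takes at most $2^{3qS}$ values. Consider a value $w=(u,u',u'')$ in which $u_1$ is
the initial state of the learner. We claim that
$\{\omega=w\}=E_1\cap E_2\cap E_3$, where
\begin{align*}
E_1&=\{Z_1,\dots,Z_s\text{ move level $j$ from $u$ to $u'$}\},\\
E_2&=\{Z_{s+1},\dots,Z_t\text{ move level $j$ from $u'$ to $u''$}\},\\
E_3&=\{Z_{t+1},\dots,Z_T\text{ move level $j-1$ from }
(u''_1,\dots,u''_{j-1})\text{ to }(u_2,\dots,u_j)\}.
\end{align*}
The three events clearly hold when $\omega=w$. Conversely, suppose they hold. If
pass $i\le j$ starts at $u_i$, then it visits $u_i'$ at time $s$ and $u_i''$ at
time $t$. If also $i<j$, it ends at $u_{i+1}$, which is where pass $i+1$ starts.
Pass $1$ does start at $u_1$, so induction on $i$ gives $\omega=w$.

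The events $E_1,E_2,E_3$ concern disjoint blocks of samples. For fixed $w$ and
$x$, conditions 1, 2, and 3 concern the same three blocks, respectively. The
blocks are independent under $\bP_x$ and under $\bP_0$. We apply \eqref{e:ident}
to each block, sum over $w$, and average over $x$, to get
\begin{equation}\label{e:three}
\bP(\mathcal B_{j,s,t})
=\bE_0\big\langle L^j_{0,s}\;\tL^j_{s,t}\,\ind{\tL^j_{s,t}>K}\;L^{j-1}_{t,T}\big\rangle
\le\frac1K\,\bE_0\big\langle\tL^j_{0,s}\,(\tL^j_{s,t})^2\,\tL^{j-1}_{t,T}\big\rangle .
\end{equation}

Under $\bP_0$, given $\omega=w$, the $i$th block has the null law conditioned on
$E_i$. Hence Lemma~\ref{l:moment} applies to each of the three blocks with this
same $\omega$. (An empty block has ratio $1$.) By H\"older's inequality with
exponents $4,2,4$,
\[
\bP(\mathcal B_{j,s,t})\le\frac{256H^8}{K}=\frac{256}{H^2}.
\]
There are at most $qT^2\le H$ triples. So the probability that all samples are
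tame and some triple overflows is at most $256/H$.

\paragraph{Success without overflow.}
Now take $\omega=(\mathbf R_0^q,\mathbf R^q_T)$, which determines $\hat x$. By the
same induction over passes, each attainable value of $\omega$ occurs exactly when
the level-$q$ automaton makes the corresponding transition. By \eqref{e:ident},
the probability that all samples are tame, nothing overflows, and $\hat x=x$ is at
most
\[
\frac{\bE_0\big[L^q_{0,T}(\hat x)\big]}{|\X|}\le\frac K{2^{\ell}}\le\frac1H .
\]
Finally, $dW(\cdot\mid b)/dQ\le2$, so the probability that some sample is not tame
is at most $2T\,Q(|\xi|>\varepsilon)$. Adding the three bounds proves the theorem.
\qed

\subsection{Proof of Theorem~\ref{t:BSC}}\label{s:BSCproof}
\paragraph{Lower bound.}
We apply Theorem~\ref{t:LB} with $k=\ell=r=n/4$, noting that
$Q(|\xi|>\varepsilon)=0$. If $2qT\le2^{cn/4}$ and
$qS\le cn^2/(16\varepsilon^2)$, the success probability is at most
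$257\cdot2^{-n/400}$. The first condition forces $n\ge4/c$, so this is less than
$1/10$. We may take $c_1=c/16$.

\paragraph{Upper bound.}
The learner stores the first $m_0=\lceil8(n+2)/\varepsilon^2\rceil$ samples, using
$m_0(n+1)$ bits. It outputs a maximizer of $x'\mapsto\sum_tY_tM(a_t,x')$. For
$x'\ne x$, the variables $Y_t(M(a_t,x)-M(a_t,x'))/2$ are independent, lie in
$[-1,1]$, and have mean $\varepsilon/2$. By Hoeffding's inequality, their sum is
nonpositive with probability at most $e^{-m_0\varepsilon^2/8}$. The error
probability is thus at most $2^ne^{-(n+2)}<1/6$.
\qed

\subsection{Proof of Theorem~\ref{t:AWGN}}
\paragraph{Lower bound.}
Let $\varepsilon=\min\{1,\ \SNR+\sqrt{2\,\SNR\ln(40T)}\}$, so that
$\varepsilon^2=O(\min\{1,\SNR\log T\})$. Since
$|\xi(y)|\le\min\{1,|y|\sqrt{\SNR}\}$,
\[
Q(|\xi|>\varepsilon)\le\bP\big(|G|>\sqrt{2\ln(40T)}\big)\le\frac1{20T}.
\]
By Theorem~\ref{t:LB}, if $2qT\le2^{cn/4}$ and $qS\le cn^2/(16\varepsilon^2)$,
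the success probability is at most $1/5$. This gives the stated bound.

\paragraph{Upper bound.}
Put $\tau=\sqrt{(\ln T)/2}$, $\varepsilon_0=\tanh(\tau\sqrt{\SNR})$, and
$m_0=\lceil8(n+2)/\varepsilon_0^2\rceil$. Since $\tanh z\ge\min\{1,z\}/2$ for
$z\ge0$,
\[
m_0=O\Big(n\Big(1+\frac1{\SNR\log T}\Big)\Big).
\]
The learner stores $(a_t,\operatorname{sign}Y_t)$ for the first $m_0$ samples
with $|Y_t|\ge\tau$. This takes $O(nm_0)$ bits.

The variable $M(a_t,x)Y_t$ has law $\mathcal N(\sqrt{\SNR},1)$ and is independent
of $a_t$. Each sample therefore qualifies with probability at least
\[
\bP(|G|\ge\tau)\ge\sqrt{2/\pi}\,e^{-(\tau+1)^2/2}\ge\tfrac14e^{-\tau^2}
=\frac1{4\sqrt T}.
\]
For $c_3$ large enough, the expected number of qualifying samples is at least
$\sqrt T/4\ge2m_0$. By the Chernoff bound, there are at least $m_0$ of them with
probability at least $5/6$.

Given $|Y_t|=y$, the sign of $Y_t$ equals the label with probability
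$(1+\tanh(y\sqrt{\SNR}))/2$. So the stored pairs are independent samples over a
binary symmetric channel with parameter at least $\varepsilon_0$. The decoder of
Section~\ref{s:BSCproof} then errs with probability at most $1/6$.
\qed

\section{Concluding remarks}\label{s:conclusion}
For a constant number of passes, Theorems~\ref{t:BSC} and~\ref{t:AWGN} determine
up to constant factors the memory needed to learn parities over the binary
symmetric and Gaussian channels. In both cases it is optimal to keep the most
reliable samples until they identify the secret. By Theorem~\ref{t:LB}, making
$q$ passes saves at most a factor of order $q$.

We do not know whether that saving can be achieved in the presence of noise,
where linear algebra no longer helps. Our results also concern recovery of the
secret. It would be useful, especially in cryptography, to have the same
multi-pass bound for distinguishing the stream from uniformly random samples.
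Finally, our constants are very small, and the right constant in the exponent of
the number of samples remains to be found.

\end{document}
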